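\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mem}{mem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Uniform-in-Time Propagation of Chaos for Globally Coupled Anosov Maps and Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ identical hyperbolic systems, in discrete or continuous time, that interact weakly through their mean field and are not subject to noise. We prove that their empirical measure stays within distance of order $N^{-1/2}$ of the self-consistent evolution, with Gaussian tails and with constants that do not depend on time. Finite marginals converge at rate $N^{-1+\alpha}$ for every $\alpha>0$, again uniformly in time. The limiting evolution has a stationary state that attracts all absolutely continuous distributions, and every physical measure of the finite system concentrates on this state. The results hold for any smooth interaction when the units are transitive Anosov diffeomorphisms, or belong to an open and dense set of transitive Anosov flows in dimension three. They hold for geodesic flows in negative curvature when the interaction has zero mean.
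\end{abstract}

\section{Introduction}

A central problem in the study of many interacting units is to decide for how long their mean-field description can be trusted. Chaos is said to propagate if units that start independent remain nearly so when their number $N$ is large, each of them following the limiting evolution. It propagates uniformly in time if the error is small at all times at once. This is what allows one to read the long-run behaviour of a finite system from the stationary states of the limit.

For smooth deterministic dynamics, propagation of chaos goes back to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}, whose estimates reach times of order $\log N$. Uniform estimates are known for many stochastic models \cite{DT,LL,MM,TT}, in which randomness erases old errors. For chaotic units without noise this task falls to the instability of the units, which also amplifies the errors. The subject was stimulated by the simulations of Kaneko \cite{Kan}, and there are rigorous examples in which the limit has several stable states while the finite system has one \cite{BL,BKZ} (see \cite{Tan} for a survey). Populations of chaotic flows are also a standard model for the onset of synchronisation \cite{OSBA,PRK}.

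Here we prove uniform-in-time propagation of chaos for weakly coupled Anosov diffeomorphisms and flows. As far as we are aware, this question has been open for both classes, and the existing results for noiseless chaotic units concern expanding maps. J\"arvenp\"a\"a \cite{Jar} proved that the invariant measures of weakly coupled analytic expanding circle maps converge as $N\to\infty$. The closest work is that of Ekstroem, Tanzi and Tenaglia \cite{ETT}. For strongly expanding circle maps with weak, possibly heterogeneous, coupling, they bound the error of the marginals in total variation by $O(\log N/N)$ at all times. Their proof uses an invariant class of regular densities, and such a class does not survive in the presence of a contracting direction. Other recent mean-field limits for deterministic chaotic units are in \cite{Cas,Che}.

Our units $x_1,\dots,x_N$ live on a compact manifold $M$, and $\mu^N_t=\frac1N\sum_i\delta_{x_i(t)}$ is their empirical measure. The interaction is a smooth map $h(x,y)\in T_xM$, and we put $h_\nu(x)=\int h(x,y)\,d\nu(y)$. In discrete time the model is
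\begin{equation}\label{Eq:Map}
x_i(t+1)=T\circ\Phi_{\eps,\mu^N_t}(x_i(t)),\qquad \Phi_{\eps,\nu}(x)=\exp_x(\eps h_\nu(x)),
\end{equation}
where $T$ is a diffeomorphism. On a flat torus, $\Phi_{\eps,\nu}(x)=x+\eps h_\nu(x)$. In continuous time the model is
\begin{equation}\label{Eq:Flow}
\dot x_i=X(x_i)+\eps h_{\mu^N_t}(x_i),
\end{equation}
where $X$ is a vector field. Replacing $\mu^N_t$ by an arbitrary probability measure gives the \emph{self-consistent evolution}
\begin{equation}\label{Eq:SC}
\mu_{t+1}=(T\circ\Phi_{\eps,\mu_t})_*\mu_t,\qquad\text{respectively}\qquad
\partial_t\mu_t+\operatorname{div}\big((X+\eps h_{\mu_t})\mu_t\big)=0 .
\end{equation}
The first equation defines the self-consistent transfer operator. The second is a Vlasov equation.

For expanding maps and small $\eps$, the stability of the fixed point of \eqref{Eq:SC} was proved by Keller \cite{Kel}, and its linear response by S\'elley and Tanzi \cite{ST} (see also \cite{Gal}). Bahsoun, Liverani and S\'elley \cite{BLS} proved uniqueness of the physical state and exponential convergence for Anosov diffeomorphisms. Han-Kwan and Rivi\`ere \cite{HR} treated small solutions of Hamiltonian Vlasov equations on negatively curved manifolds. These results concern the limiting evolution. For flows the finite system presents a further difficulty. It has $N$ nearly neutral directions, and no mixing or uniqueness theorem is available for it.

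Our approach is built on an idea of S\'elley and Tanzi \cite{ST}. They differentiate the fixed density with respect to a parameter by keeping regularity and convergence apart. The iterates, viewed as curves in the parameter, have two bounded derivatives. They converge in a weak sense, and so their first derivatives must converge too. We apply this scheme to the \emph{finite} system, taking as parameter a displacement of one unit at one time. We bound the derivatives of averages in this parameter independently of $N$, and the weak convergence requires only the mixing of a \emph{single} unit. Interpolation then shows that the effect of a fluctuation of the mean field on averages decays exponentially, although its effect on orbits grows exponentially.

Two questions are not settled here. We do not know whether the rate $N^{-1+\alpha}$ for marginals can be improved to $N^{-1}$. Also, for flows with a general interaction we need mixing estimates that are uniform near the given flow, and we establish these only on an open and dense set.

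\subsection{Setup}

\paragraph{Function spaces and norms} Smooth means $C^\infty$. The manifold $M$ is compact, connected, without boundary and isometrically embedded in $\R^d$. Its normalised volume is $\lambda$, and $\mc P$ is the set of probability measures on $M$. Fix a finite atlas of coordinate balls whose charts extend smoothly to larger balls, and use product charts on powers of $M$. For a function $G$ on such a power, $|G|_m(x)$ is the largest absolute value at $x$ of a partial derivative of order $0,\dots,m$ in these charts. We stress that this is a maximum over the units and not a sum. Put $\|G\|_{C^m}=\sup|G|_m$.

Let $\mc E$ be an orthonormal basis of $L^2(\lambda)$ with $(1-\Delta)\phi=\Lambda_\phi^2\phi$ for $\phi\in\mc E$. The Sobolev embedding and Weyl's law give
\begin{equation}\label{Eq:Eigen}
\|\phi\|_{C^m}\le K_m\Lambda_\phi^{m+d},\qquad \sum_\phi\Lambda_\phi^{-d-1}<\infty .
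\end{equation}
The norm of $H^{-j}(M)$ is $\|\nu\|_{-j}=(\sum_\phi\Lambda_\phi^{-2j}|\nu(\phi)|^2)^{1/2}$. With $r$ as in assumption (M) below, we set $k=r+2d+1$ and $\|\cdot\|=\|\cdot\|_{-k}$. This norm metrises weak convergence on $\mc P$, and
\begin{equation}\label{Eq:Norm}
\|\nu\|\le\sum_\phi\Lambda_\phi^{-k}|\nu(\phi)|,\qquad \sum_\phi\Lambda_\phi^{-k}\|\phi\|_{C^r}<\infty .
\end{equation}

\paragraph{Uncoupled Dynamics} The map $T$ and the field $X$ are smooth. In continuous time, $T$ denotes the time-one map of $X$. We assume the following.
\begin{itemize}
\item[(H)] There is a continuous $DT$-invariant splitting $TM=E^u\oplus E^{cs}$ such that some iterate of $DT$ uniformly expands $E^u$, and $\lim_n\frac1n\log\sup_x\|DT^n|_{E^{cs}(x)}\|\le0$.
\end{itemize}
All Anosov diffeomorphisms and flows satisfy (H).

\paragraph{Mean-Field Coupling} We say that a map or flow $U^t$ \emph{mixes exponentially to} $\mu\in\mc P$, with constants $C,c>0$ and an integer $r\ge2$, if
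\begin{equation}\label{Eq:Mix}
\left|\int (f\circ U^t)\,g\,d\lambda-\mu(f)\int g\,d\lambda\right|\le Ce^{-ct}\|f\|_{C^r}\|g\|_{C^r}\qquad\text{for all }t\ge0 .
\end{equation}
Then $\mu=\lim_tU^t_*\lambda$ is invariant. The dynamics \emph{frozen at} $\nu\in\mc P$ is the map $T\circ\Phi_{\eps,\nu}$, or the flow of $X+\eps h_\nu$. Our second assumption is the following.
\begin{itemize}
\item[(M)] For all small $|\eps|$ there is $\mu_*=\mu_*(\eps)\in\mc P$ such that the dynamics frozen at $\mu_*$ mixes exponentially to $\mu_*$, with constants $C,c,r$ independent of $\eps$.
\end{itemize}
In particular $\mu_*$ is a stationary solution of \eqref{Eq:SC}. Assumption (M) is verified in Theorem \ref{Thm:Anosov}.

\paragraph{Coupled Dynamics} In discrete time let $T_\nu=T\circ\Phi_{\eps,\nu}$. In continuous time let $T_\nu$ be the time-one map of the field $X+\eps h_{\nu_t}$, where $\nu_t$ is the unique solution \cite{Dob} of the Vlasov equation with $\nu_0=\nu$. Empirical measures solve \eqref{Eq:SC}, so in both cases
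\[
x_i(t+1)=T_{\mu^N_t}(x_i(t)),\qquad \mu_{t+1}=(T_{\mu_t})_*\mu_t .
\]
The map $T_*:=T_{\mu_*}$ is the time-one map of the dynamics frozen at $\mu_*$. For $x\in M^N$ write $\mu^N(x)=\frac1N\sum_i\delta_{x_i}$. A map $F$ of $M^N$ is \emph{admissible} if
\begin{equation}\label{Eq:Adm}
F_j(x)=T_{(1-u)\nu+u\mu^N(x)}(x_j),\qquad j=1,\dots,N,
\end{equation}
for some $\nu\in\mc P$ and $u\in[0,1]$. The value $u=1$ gives the coupled system, and $u=0$ gives an uncoupled one.

\paragraph{Smooth densities} The only randomness is in the initial condition, and $\E$ denotes the average over it. For a positive smooth density $\rho$ on $M^N$, let $[\rho]_m$ be the supremum of the absolute values of the partial derivatives of $\log\rho$ of orders $1,\dots,m$. If $\rho=\rho_0^{\otimes N}$, then $[\rho]_m=[\rho_0]_m$.

The letter $K$ stands for constants that depend only on $M$, on $T$ or $X$, on $h$ and on the constants in (M). The letter $\tilde K$ stands for constants that may also depend on a density $\rho_0$ on $M$ and on the numbers $[\rho]_m$. Further dependence is shown by subscripts. These constants do not otherwise depend on $N$, and they never depend on $\eps$ or on time.

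\subsection{Summary of the results and outline of the paper}

The first theorem concerns the limiting evolution.

\begin{theorem}\label{Thm:Limit}
Assume (H) and (M). There are $\eps_0,\gamma>0$ such that, for $|\eps|\le\eps_0$, every solution of \eqref{Eq:SC} with $\mu_0\ll\lambda$ converges weakly to $\mu_*$. If $\mu_0$ has a positive smooth density $\rho_0$, then $\|\mu_t-\mu_*\|\le\tilde Ke^{-\gamma t}$.
\end{theorem}

\begin{remark}
For Anosov diffeomorphisms the exponential convergence is due to \cite{BLS}. We have not found it in the literature for flows. The threshold $\eps_0$ does not depend on the initial distribution, which need not be close to equilibrium.
\end{remark}

The second theorem is the main result.

\begin{theorem}\label{Thm:Main}
Assume (H) and (M). There is $\eps_0>0$ such that the following holds for $|\eps|\le\eps_0$ and all $N$. In (i) and (ii), the points $x_i(0)$ are independent with a common positive smooth density $\rho_0$, and $\mu_t$ solves \eqref{Eq:SC} with $\mu_0=\rho_0\lambda$.
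\begin{itemize}
\item[(i)] We have
\[
\sup_{t\ge0}\ \E\exp\left(N\|\mu^N_t-\mu_t\|^2/\tilde K\right)\le2 .
\]
\item[(ii)] For every $\alpha>0$, $j\le N$ and $g\in C^\infty(M^j)$,
\[
\sup_{t\ge0}\left|\E\, g(x_1(t),\dots,x_j(t))-\mu_t^{\otimes j}(g)\right|\le\tilde K_{g,\alpha}N^{-1+\alpha}.
\]
\item[(iii)] For an arbitrary absolutely continuous initial law on $M^N$,
\[
\limsup_{t\to\infty}\ \E\exp\left(N\|\mu^N_t-\mu_*\|^2/K\right)\le2 .
\]
The integral of $\exp(N\|\mu^N(x)-\mu_*\|^2/K)$ with respect to any physical measure of the finite system is at most $2$.
\end{itemize}
\end{theorem}

Here a measure is physical if it is the weak limit of the time averages for a set of initial points of positive volume. Point (iii) shows that the limits $N\to\infty$ and $t\to\infty$ can be exchanged, and that approximate independence is created even if it is absent at the start. The scale $N^{-1/2}$ in (i) and (iii) is optimal, see Remark \ref{Rem:Sharp}.

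The third theorem identifies systems to which these results apply.

\begin{theorem}\label{Thm:Anosov}
Assumptions (H) and (M) hold in each of the following cases.
\begin{itemize}
\item[(a)] $T$ is a transitive Anosov diffeomorphism, and $h$ is arbitrary.
\item[(b)] $\dim M=3$, the field $X$ belongs to a certain $C^\infty$-open and dense subset of the transitive Anosov vector fields, and $h$ is arbitrary.
\item[(c)] The uncoupled system is a contact Anosov flow, a topologically mixing Anosov flow in dimension three, or an ergodic toral automorphism, and $h_\mu=0$ for its physical measure $\mu$.
\end{itemize}
\end{theorem}

\begin{remark}
Case (c) contains the geodesic flow of any compact negatively curved manifold, with any interaction that is odd in the velocity of the second unit. Hyperbolicity alone is not enough. Let $X$ be a suspension with roof $1$ and phase $\vartheta:M\to\R/\mathbb Z$, and let $h(x,y)=\sin(2\pi(\vartheta(y)-\vartheta(x)))X(x)$. Uniformly distributed phases remain so under \eqref{Eq:SC}. In the finite system the phases are identical Kuramoto oscillators, which synchronise almost surely for every $\eps>0$ \cite{WS}.
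\end{remark}

The proofs rest on two propositions, established in Section \ref{Sec:Smooth}. Let $\Pi$ be the nearest-point projection onto $M$. For small $\theta\in\R^d$ define the displacement $\Theta_\theta(y)=\Pi(y+\theta)$. Given admissible maps $F_0,\dots,F_{n-1}$, a time $0\le t<n$ and a unit $i$, let $H_t$ be $F_t$ followed by $\Theta_\theta$ in the $i$-th coordinate. Let $H_l=F_l$ for $l\ne t$. Consider the orbit
\[
x(l+1)=H_l(x(l)),
\]
where $x(0)$ has a positive smooth density $\rho$ on $M^N$.

\begin{proposition}\label{Prop:Curves}
Assume (H), and let $\kappa>0$ be small enough. There are $\eps_1,\delta_0>0$ such that, for $|\eps|\le\eps_1$, $|\theta|\le\delta_0$, all $m\ge1$ and all smooth $G$ on $M^N\times M^N$,
\[
\left|D_\theta^m\,\E\,G(x(t),x(n))\right|\le K_{m,\kappa}\left(1+[\rho]_me^{-\kappa t}\right)^me^{m\kappa(n-t)}\,\E\,|G|_m(x(t),x(n)).
\]
\end{proposition}

\begin{remark}
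This proposition takes the place of the invariant set of curves in \cite{ST}. Its proof integrates by parts in the unstable direction, as in the work of Ruelle \cite{Rue} and, with neutral directions, of Dolgopyat \cite{Dol}. Formulae expressing the resulting divergence along an orbit appear in \cite{NT}. The point here is that the bounds do not depend on $N$.
\end{remark}

Put $q=d+r+k+1$. From now on we fix $\kappa\le c/(64q^2)$ for which Proposition \ref{Prop:Curves} holds, and we take $|\eps|\le\min(\eps_1,1)$ in the range of (M). Define the memory of a map $\psi:M\to M$ by
\[
\mem(\psi)=\sup\left\{\left|\int(f\circ\psi)\,g\,d\lambda\right|:\ \|f\|_{C^r}\le1,\ \|g\|_{C^r}\le1,\ \int g\,d\lambda=0\right\}.
\]
We let $\psi$ act on $M^N$ coordinatewise, and write $\nabla_i$ for the gradient in the $i$-th coordinate.

\begin{proposition}\label{Prop:Decay}
Let $F_0,\dots,F_t$ be admissible, let $x(t)$ be as above, and put $y=F_t(x(t))$. Let $\psi$ be a composition of $s-1\ge0$ maps of the form $T_\nu$, with $\mem(\psi)\le Ae^{-bs}$ and $b\ge8q\kappa$. Let $Y:M^N\to\R^d$ and $\Psi:M^N\to\R$ be smooth, with $Y(x(t))\in T_{y_i}M$. Suppose that $|\Psi|_r\le W$, where $W$ is continuous and does not depend on the $i$-th coordinate. Then
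\[
\left|\E\big[Y(x(t))\cdot\nabla_i(\Psi\circ\psi)(y)\big]\right|\le K\left(1+A+[\rho]_2^2e^{-\kappa t}\right)e^{-bs/(4q)}\,\E\big[|Y|_2(x(t))\,W(\psi(y))\big].
\]
\end{proposition}

In Section \ref{Sec:Limit} we deduce Theorem \ref{Thm:Limit} from the case $N=1$. In Section \ref{Sec:Chaos} we prove Theorem \ref{Thm:Main} by replacing the limiting dynamics with the coupled one, a step at a time. Such telescoping comparisons are familiar from stochastic models \cite{DT,MM}. Section \ref{Sec:Anosov} contains the proof of Theorem \ref{Thm:Anosov}, and Appendix \ref{App} collects elementary estimates. By \eqref{Eq:Lip} there, bounds on $\|\mu_t-\mu_*\|$, $\|\mu_t^N-\mu_t\|$ and $\|\mu^N_t-\mu_*\|$ need only be proved at integer times. Times are integers in Sections \ref{Sec:Smooth}--\ref{Sec:Chaos} unless stated otherwise.

\section{Smooth Dependence of Averages on the Displacement of One Unit}\label{Sec:Smooth}

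We compensate the displacement by moving the initial condition, in such a way that the whole orbit changes little.

\begin{proof}[Proof of Proposition \ref{Prop:Curves}]
Put $s=n-t$. In this proof constants may depend on $\kappa$.

\medskip\noindent\textbf{Step 1: A linear boundary value problem.}
By (H), for small $\kappa$ there are continuous norms on $E^u$ and $E^{cs}$ that $DT$ multiplies by at least $e^{2\kappa}$ and by at most $e^{\kappa/2}$, respectively. For a tangent vector $\xi=(\xi_1,\dots,\xi_N)$ to $M^N$ put
\[
|\xi|^u=\sum_j|\xi_j^u|,\qquad|\xi|^{cs}=\sum_j|\xi_j^{cs}|,\qquad|\xi|_{\ell^1}=|\xi|^u+|\xi|^{cs}.
\]
Let $\beta=(1-e^{-\kappa/2})/4$. The maps $H_l$ satisfy \eqref{Eq:Close} with $|\eps|+|\theta|$ in place of $|\eps|$. The splitting and the norms are uniformly continuous on $M$. Hence there are $\eps_1,\delta_0>0$, independent of $N$, such that
\begin{equation}\label{Eq:Cones}
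|\xi|^u\le e^{-2\kappa}|DH_l\,\xi|^u+\beta|\xi|_{\ell^1},\qquad|DH_l\,\xi|^{cs}\le e^{\kappa/2}|\xi|^{cs}+\beta|\xi|_{\ell^1}.
\end{equation}
We take $2\delta_0$ smaller than the radius of a tubular neighbourhood of $M$. Choose a \emph{smooth} splitting of $TM$ so close to $E^u\oplus E^{cs}$ that its projections $\pi^u,\pi^{cs}$, acting on each unit, satisfy
\begin{equation}\label{Eq:Proj}
|\xi|^u\le|\pi^u\xi|_{\ell^1}+\beta|\xi|_{\ell^1},\qquad|\xi|^{cs}\le|\pi^{cs}\xi|_{\ell^1}+\beta|\xi|_{\ell^1}.
\end{equation}

For a sequence $\xi(l)\in T_{x(l)}M^N$, $0\le l\le n$, define $\zeta=L\xi$ by
\[
\zeta(-)=\pi^{cs}\xi(0),\qquad\zeta(l)=\xi(l+1)-DH_l\,\xi(l)\quad(0\le l<n),\qquad\zeta(+)=\pi^u\xi(n).
\]
To each row $\iota\in\{-,0,\dots,n-1,+\}$ we attach a time $l_\iota$, equal to $0$ for $\iota=-$, to $n$ for $\iota=+$, and to $\iota$ otherwise. We use the norms
\[
\|\xi\|_\kappa=\sum_le^{\kappa(t-l)}|\xi(l)|_{\ell^1},\qquad\|\zeta\|_\kappa=\sum_\iota e^{\kappa(t-l_\iota)}|\zeta(\iota)|_{\ell^1},
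\]
and the corresponding operator norms. Write $\|\xi\|_\kappa=\|\xi\|^u_\kappa+\|\xi\|^{cs}_\kappa$. Sum \eqref{Eq:Cones} over $l<n$ with these weights, and use \eqref{Eq:Proj} for $|\xi(n)|^u$ and $|\xi(0)|^{cs}$. This gives
\[
\|\xi\|_\kappa^u\le e^{-\kappa}\|\xi\|_\kappa^u+\|\zeta\|_\kappa+\beta\|\xi\|_\kappa,\qquad
\|\xi\|_\kappa^{cs}\le e^{-\kappa/2}\|\xi\|_\kappa^{cs}+\|\zeta\|_\kappa+2\beta\|\xi\|_\kappa .
\]
Therefore $\beta\|\xi\|_\kappa\le2\|L\xi\|_\kappa$. The domain and the target of $L$ have the same dimension. So $\Gamma=L^{-1}$ exists, depends smoothly on $(x(0),\theta)$, and satisfies $\|\Gamma\|_\kappa\le2/\beta$.

\medskip\noindent\textbf{Step 2: Derivatives of the orbit.}
For $a=1,\dots,d$ let $\xi^a=\Gamma\zeta^a$, where $\zeta^a(t)=\partial_{\theta_a}H_t$ and the other rows of $\zeta^a$ vanish. Then $\xi^a(0)$ is a smooth vector field on $M^N$ depending on $\theta$. Put
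\[
\mc D_a=\partial_{\theta_a}+\xi^a(0)\cdot\nabla_{x(0)} .
\]
Differentiating $x(l+1)=H_l(x(l))$ shows by induction that $\mc D_ax(l)=\xi^a(l)$ for all $l$.

The estimates that follow are pointwise. Near a given $(x(0),\theta)$ we choose a chart of the atlas around each $x_j(l)$, and use fixed frames of the two smooth bundles over each chart. All objects then become vectors and matrices, and the norms change by factors independent of $N$ and $n$. By \eqref{Eq:Tensor} and the chain rule, the derivatives of $H_l$ have the following property.
\begin{itemize}
\item[(S)] If at least one of the indices $j,i_1,\dots,i_m$ is held fixed, then the sum of $|\partial_{i_1}\cdots\partial_{i_m}H_{l,j}|$ over the others is at most $K_m$. The same is true of each $\theta$-derivative, and these vanish unless $l=t$ and $j=i$.
\end{itemize}

Let $\mc D^m$ denote any composition of $m$ of the operators $\mc D_a$. We claim that
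\begin{equation}\label{Eq:DerXi}
\|\mc D^m\xi^a\|_\kappa+\|\mc D^m\Gamma\|_\kappa\le K_me^{m\kappa s},\qquad m\ge0 .
\end{equation}
All the weights are at least $e^{-\kappa s}$, and the weight at time $0$ is $e^{\kappa t}$. So \eqref{Eq:DerXi} at order $m-1$ implies
\begin{equation}\label{Eq:DerX}
\sum_l|\mc D^mx(l)|_{\ell^1}\le K_me^{m\kappa s},\qquad|\mc D^mx(0)|_{\ell^1}\le K_me^{m\kappa s-\kappa t},\qquad m\ge1 .
\end{equation}
For $m=0$ the claim follows from Step 1, because $\zeta^a(t)$ has only one nonzero component. Suppose that it holds at all orders below $m$. Each block of $\mc D^pL$ or $\mc D^p\zeta^a$, with $1\le p\le m$, is a sum of derivatives of $H_l$, $\pi^u$ or $\pi^{cs}$ applied to vectors $\mc D^{p_1}x(l),\mc D^{p_2}x(l),\dots$ with $p_1+p_2+\dots\le p$. By (S) and \eqref{Eq:DerX}, both have norm at most $K_pe^{p\kappa s}$. Next, $\mc D^m\Gamma$ is a sum of products $\pm\Gamma(\mc D^{p_1}L)\Gamma(\mc D^{p_2}L)\cdots\Gamma$ with $p_1+p_2+\dots=m$. This bounds $\mc D^m\Gamma$, and Leibniz's rule applied to $\xi^a=\Gamma\zeta^a$ completes the induction.

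\medskip\noindent\textbf{Step 3: The divergence.}
Let $\Delta_a$ be the divergence of $\xi^a(0)$ with respect to the measure $\rho\lambda^{\otimes N}$. We claim that
\begin{equation}\label{Eq:Div}
|\mc D^m\Delta_a|\le K_m\left(1+[\rho]_{m+1}e^{-\kappa t}\right)e^{(m+1)\kappa s},\qquad m\ge0 .
\end{equation}
In coordinates, $\Delta_a$ is the sum of $\tr(\partial\xi^a(0)/\partial x(0))$ and of the derivative along $\xi^a(0)$ of the logarithm of the density. The second term satisfies \eqref{Eq:Div} by the second bound in \eqref{Eq:DerX}.

Consider the trace. With $\xi^a$ held fixed, row $\iota$ of $L\xi^a-\zeta^a$ depends on the orbit only through $x(l_\iota)$. Let $R_\iota$ be its derivative in that variable. Thus
\[
R_l=-D^2H_l(\xi^a(l),\cdot)-D\partial_{\theta_a}H_l\qquad(0\le l<n),
\]
while $R_\pm$ are block diagonal, with $j$-th block linear in $\xi^a_j(l_\pm)$. Let $J_l=\partial x(l)/\partial x(0)$, and let $\Gamma_{l,\iota}$ be the block of $\Gamma$ that sends row $\iota$ to time $l$. Differentiating $L\xi^a=\zeta^a$ gives
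\[
\frac{\partial\xi^a(0)}{\partial x(0)}=-\sum_\iota\Gamma_{0,\iota}R_\iota J_{l_\iota}.
\]
The factors $J_l$ are exponentially large, but they disappear from the trace. Indeed, if $\zeta$ is supported in row $\iota$, then $\xi=\Gamma\zeta$ satisfies $\xi(l+1)=DH_l\,\xi(l)$ for all $l<l_\iota$. Hence $J_{l_\iota}\Gamma_{0,\iota}=\Gamma_{l_\iota,\iota}$, and by cyclicity
\begin{equation}\label{Eq:Trace}
\tr\frac{\partial\xi^a(0)}{\partial x(0)}=-\sum_\iota\tr\left(\Gamma_{l_\iota,\iota}R_\iota\right).
\end{equation}

Row $\iota$ and time $l_\iota$ carry the same weight. By \eqref{Eq:DerXi}, every entry of $\mc D^p\Gamma_{l_\iota,\iota}$ is therefore at most $K_pe^{p\kappa s}$ in absolute value. Write $\Sigma(R)$ for the sum of the absolute values of all entries of a matrix $R$. A term of $\mc D^pR_\iota$ either contains a vector $\mc D^{p'}\xi^a(l_\iota)$, or comes from $D\partial_{\theta_a}H_t$. In the first case we apply (S) with the index of that vector fixed, or use that $R_\pm$ are block diagonal. In the second case $\iota=t$, and we apply (S) with $j=i$ fixed. Together with \eqref{Eq:DerX} this yields
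\[
\sum_\iota\Sigma(\mc D^pR_\iota)\le K_pe^{(p+1)\kappa s}.
\]
Since $|\tr(BR)|\le\Sigma(R)\max|B_{jj'}|$, applying $\mc D^m$ to \eqref{Eq:Trace} proves \eqref{Eq:Div}.

\medskip\noindent\textbf{Step 4: Integration by parts.}
For any smooth function $Z$ of $(x(0),\theta)$, the divergence theorem on $M^N$ gives $\partial_{\theta_a}\E Z=\E[(\mc D_a+\Delta_a)Z]$. Take $Z=G(x(t),x(n))$ and iterate:
\[
\partial_{\theta_{a_m}}\cdots\partial_{\theta_{a_1}}\E Z=\E\left[(\mc D_{a_m}+\Delta_{a_m})\cdots(\mc D_{a_1}+\Delta_{a_1})Z\right].
\]
The integrand is a sum of terms $\mc D^{p_0}Z\prod_{j\ge1}\mc D^{p_j}\Delta$ with $p_0+\sum_{j\ge1}(p_j+1)=m$. By \eqref{Eq:DerX} we have $|\mc D^{p_0}Z|\le K_me^{p_0\kappa s}|G|_m(x(t),x(n))$. The proposition now follows from \eqref{Eq:Div}.
\end{proof}

The next two lemmas supply the weak estimate and the interpolation. A \emph{test function} is a smooth function $\chi$ on $\R^d$, supported in $\{|\theta|<\delta_0\}$, with zero integral.

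\begin{lemma}\label{Lem:Smoothing}
If $\chi$ is a test function and $f\in C^r(M)$, then $v(y)=\int f(\psi(\Theta_\theta y))\chi(\theta)\,d\theta$ satisfies
\[
\|v\|_{C^k}\le K\mem(\psi)\|f\|_{C^r}\|\chi\|_{C^{r+k}} .
\]
\end{lemma}
\begin{proof}
We have $v(y)=\int f(\psi(\Pi w))\chi(w-y)\,dw$. Let $g$ be a derivative in $y$ of $\chi(\cdot-y)$, of order at most $k$. It has zero integral and is supported in the $\delta_0$-neighbourhood of $M$. Integration along the normal fibres shows that $\Pi_*(g\,dw)$ has a density with respect to $\lambda$, with zero integral and $C^r$ norm at most $K\|\chi\|_{C^{r+k}}$. It remains to apply the definition of $\mem(\psi)$.
\end{proof}

\begin{lemma}\label{Lem:Interp}
Let $m\ge2$, $s\ge0$ and $b\ge8q\kappa$. Suppose that a smooth function $I$ on $\{|\theta|\le\delta_0\}$ satisfies
\[
|D^mI|\le Ue^{m\kappa s},\qquad\left|\int I\chi\,d\theta\right|\le Ve^{-bs}\|\chi\|_{C^{r+k}}
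\]
for all test functions $\chi$. Then for every $\vartheta\in(0,1]$,
\[
|DI(0)|\le K_m\left(\vartheta^{m-1}U+\vartheta^{-q}V\right)e^{-bs/(4q)}.
\]
\end{lemma}
\begin{proof}
Let $\omega$ be smooth and supported in the open unit ball, with integral one and vanishing moments of orders $1,\dots,m-2$. Put $\omega_\delta=\delta^{-d}\omega(\cdot/\delta)$ for $\delta\le\delta_0$. By Taylor's formula, $\partial_aI(0)$ differs from
\[
\int(\partial_aI)\,\omega_\delta\,d\theta=-\int I\,\partial_a\omega_\delta\,d\theta
\]
by at most $K_m\delta^{m-1}Ue^{m\kappa s}$. Moreover $\partial_a\omega_\delta$ is a test function with $C^{r+k}$ norm at most $K_m\delta^{-q}$. Take $\delta=\delta_0\vartheta e^{-bs/(2q)}$. The second term then decays like $e^{-bs/2}$. For the first,
\[
m\kappa-\frac{(m-1)b}{2q}\le-\frac{(3m-4)b}{8q}\le-\frac b{4q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Decay}]
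Let $Y^a$ be the coordinates of $Y$ in $\R^d$, and put
\[
I_a(\theta)=\E\left[Y^a(x(t))\,\Psi\big(\psi(y_1),\dots,\psi(\Theta_\theta y_i),\dots,\psi(y_N)\big)\right].
\]
The derivative of $\theta\mapsto\Theta_\theta y_i$ at $0$ is the orthogonal projection onto $T_{y_i}M$. The quantity to be bounded is therefore $|\sum_a\partial_aI_a(0)|$. Let $Q=\E[|Y|_2(x(t))W(\psi(y))]$.

Apply Proposition \ref{Prop:Curves} with $n=t+s$, taking for $F_{t+1},\dots,F_{n-1}$ the uncoupled maps that make up $\psi$. The displacement affects only the $i$-th coordinate of $x(n)$, so $W(x(n))=W(\psi(y))$ for all $\theta$. We obtain
\[
|D^2I_a|\le K\left(1+[\rho]_2^2e^{-\kappa t}\right)e^{2\kappa s}Q .
\]
On the other hand, for fixed $x(0)$ we may apply Lemma \ref{Lem:Smoothing} to $\Psi$ as a function of its $i$-th coordinate. Averaging over $x(0)$ gives $|\int I_a\chi|\le KAe^{-bs}Q\|\chi\|_{C^{r+k}}$ for every test function $\chi$. Lemma \ref{Lem:Interp} with $m=2$ and $\vartheta=1$ concludes the proof.
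\end{proof}

\section{Convergence to Equilibrium for the Self-Consistent Evolution}\label{Sec:Limit}

Put
\[
c_1=\frac c{4q},\qquad\gamma=\frac{c_1}2,\qquad c_2=\frac\gamma{4q}.
\]
By the choice of $\kappa$, both $b=c$ and $b=\gamma$ are allowed in Proposition \ref{Prop:Decay}. We first consider one unit driven by a prescribed field.

\begin{lemma}\label{Lem:Driven}
Let $\nu_0,\dots,\nu_{n-1}\in\mc P$, let $\rho$ be a positive smooth density on $M$, and let $\|f\|_{C^r}\le1$. Then
\begin{multline*}
\left|\int f\circ T_{\nu_{n-1}}\circ\dots\circ T_{\nu_0}\,\rho\,d\lambda-\mu_*(f)\right|\\
\le C\|\rho\|_{C^r}e^{-cn}+K|\eps|\sum_{t<n}\left(1+[\rho]_2^2e^{-\kappa t}\right)e^{-c_1(n-t)}\|\nu_t-\mu_*\|.
\end{multline*}
\end{lemma}
\begin{proof}
We may assume that $f$ is smooth. Let $x(0)$ have density $\rho$, let $x(t+1)=T_{\nu_t}x(t)$, and put $y_t(u)=T_{\mu_*+u(\nu_t-\mu_*)}x(t)$. Then
\[
\E f(x(n))-\E f(T_*^nx(0))=\sum_{t<n}\int_0^1\E\left[\partial_uy_t\cdot\nabla(f\circ T_*^{n-t-1})(y_t)\right]du .
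\]
By Lemma \ref{Lem:Reg}, $\partial_uy_t=Y(x(t))$ with $\|Y\|_{C^2}\le K|\eps|\|\nu_t-\mu_*\|$. By (M), $\mem(T_*^{s-1})\le Ke^{-cs}$. We bound each term of the sum by Proposition \ref{Prop:Decay} with $N=1$, $\Psi=f$ and $W=1$. Finally, (M) compares $\E f(T_*^nx(0))$ with $\mu_*(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Limit}]
Let $\mu_0=\rho_0\lambda$ with $\rho_0$ positive and smooth. Lemma \ref{Lem:Driven} with $\nu_t=\mu_t$, together with \eqref{Eq:Norm}, gives
\begin{equation}\label{Eq:VolterraLimit}
\|\mu_n-\mu_*\|\le\tilde Ke^{-cn}+|\eps|\sum_{t<n}\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_1(n-t)}\|\mu_t-\mu_*\|.
\end{equation}
Multiply by $e^{\gamma n}$ and apply Lemma \ref{Lem:Gronwall} with $b=\gamma$. It follows that $e^{\gamma n}\|\mu_n-\mu_*\|\le\tilde K$ for $|\eps|\le\eps_0$, where $\eps_0$ depends on $K$ but not on $\tilde K$.

Now let $\mu_0\ll\lambda$ be arbitrary. Choose a positive smooth density $\rho_0$ within $\delta$ of $d\mu_0/d\lambda$ in $L^1$. Apply Lemma \ref{Lem:Driven} to $\rho_0$, still with $\nu_t=\mu_t$. This gives \eqref{Eq:VolterraLimit} with an additional term $K\delta$. By Lemma \ref{Lem:Gronwall}, $\limsup_n\|\mu_n-\mu_*\|\le2K\delta$, and $\delta$ is arbitrary.
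\end{proof}

For a solution $\mu_t$ of \eqref{Eq:SC} put $\psi_{t,n}=T_{\mu_{n-1}}\circ\dots\circ T_{\mu_t}$, with $\psi_{n,n}$ the identity.

\begin{lemma}\label{Lem:Memory}
If $\mu_0$ has a positive smooth density, or $\mu_0=\mu_*$, then for $t<n$
\[
\mem(\psi_{t+1,n})\le\left(K+\tilde Ke^{-\kappa t}\right)e^{-\gamma(n-t)} .
\]
\end{lemma}
\begin{proof}
Let $g$ be smooth, with $\|g\|_{C^r}\le1$ and zero integral. Apply Lemma \ref{Lem:Driven} to the sequence $\mu_{t+1},\dots,\mu_{n-1}$ and to the densities $1+g/2$ and $1$, and subtract. By Theorem \ref{Thm:Limit},
\[
\mem(\psi_{t+1,n})\le Ke^{-c(n-t)}+\tilde K\sum_{l<n}e^{-c_1(n-l)}e^{-\gamma l}\le Ke^{-c(n-t)}+\tilde Ke^{-\gamma n}.
\]
This suffices, since $\kappa\le\gamma\le c$.
\end{proof}

\section{Propagation of Chaos}\label{Sec:Chaos}

Let $x(t)$ be the orbit of the coupled system, where $x(0)$ has a positive smooth density $\rho$ on $M^N$. Let $\mu_t$ be as in Lemma \ref{Lem:Memory}. For the moment we assume no relation between $\rho$ and $\mu_0$. Put $\eta_t=\mu^N_t-\mu_t$.

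Fix a final time $n$ and a smooth function $f$ on $M$, and define
\[
z_t=\mu^N_t(f\circ\psi_{t,n})-\mu_n(f),\qquad0\le t\le n .
\]
Then $z_n=\eta_n(f)$, whereas $z_0$ involves only the uncoupled dynamics. For $t<n$ and $u\in[0,1]$ let
\[
y_j(u)=T_{\mu_t+u\eta_t}(x_j(t)),\qquad z(u)=\frac1N\sum_jf(\psi_{t+1,n}(y_j(u)))-\mu_n(f).
\]
We have $z(0)=z_t$ and $z(1)=z_{t+1}$, and the map $x(t)\mapsto y(u)$ is admissible. By \eqref{Eq:Y}, $\partial_uy_i=Y_i(x(t))$ with
\begin{equation}\label{Eq:Yi}
|Y_i|_m(x(t))\le K_m|\eps|\left(\|\eta_t\|+N^{-1}\right).
\end{equation}

For $2\le p\le N$ put
\[
\langle z\rangle=(z^2+p/N)^{1/2},\qquad w_t=\big\|\,\|\eta_t\|\,\big\|_{L^p}+N^{-1},
\]
where $L^p$ refers to the law of $x(0)$. The constants in the next lemma do not depend on $p$.

\begin{lemma}\label{Lem:Moments}
If $\|f\|_{C^r}\le1$, then
\[
\Big|\|\langle\eta_n(f)\rangle\|_{L^p}-\|\langle z_0\rangle\|_{L^p}\Big|\le|\eps|\sum_{t<n}\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_2(n-t)}w_t .
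\]
\end{lemma}
\begin{proof}
Let $P(z)=\langle z\rangle^p$. Then $|P^{(j)}(z)|\le K_jp^j\langle z\rangle^{p-j}$. Also $p/(N\langle z\rangle)\le\sqrt{p/N}\le1$. Hence, for $|z-z'|\le1/N$ and $j\ge0$,
\begin{equation}\label{Eq:P}
\langle z'\rangle^{p-1}\le e\langle z\rangle^{p-1},\qquad N^{-j}|P^{(j+1)}(z')|\le K_j\,p\langle z\rangle^{p-1}.
\end{equation}
For $v\in M^N$ let $\hat z_i(v)=\frac1N\sum_{j\ne i}f(v_j)-\mu_n(f)$, and define
\[
\Psi_i(v)=N\left[P\Big(\hat z_i+\frac{f(v_i)}N\Big)-P(\hat z_i)\right]=f(v_i)\int_0^1P'\Big(\hat z_i+\frac{\tau f(v_i)}N\Big)d\tau .
\]
By \eqref{Eq:P}, $|\Psi_i|_r\le W_i:=Kp\langle\hat z_i\rangle^{p-1}$, and $W_i$ does not depend on $v_i$. The chain rule gives
\[
\frac d{du}\E P(z(u))=\frac1N\sum_i\E\left[Y_i(x(t))\cdot\nabla_i(\Psi_i\circ\psi_{t+1,n})(y(u))\right].
\]
Apply Proposition \ref{Prop:Decay} to each term, using Lemma \ref{Lem:Memory} and \eqref{Eq:Yi}. By \eqref{Eq:P} we may replace $\hat z_i(\psi_{t+1,n}(y(u)))$ with $z(u)$ in the result. Thus
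\[
\left|\frac d{du}\E\langle z(u)\rangle^p\right|\le|\eps|\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_2(n-t)}\,p\,\E\left[\langle z(u)\rangle^{p-1}\left(\|\eta_t\|+N^{-1}\right)\right].
\]
By H\"older's inequality the last expectation is at most $\|\langle z(u)\rangle\|_{L^p}^{p-1}w_t$. Therefore
\[
\left|\frac d{du}\|\langle z(u)\rangle\|_{L^p}\right|\le|\eps|\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_2(n-t)}w_t .
\]
Integrate over $u\in[0,1]$ and sum over $t<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main} Points (i) and (iii)]
Let $z_0^{\phi,n}$ be the variable $z_0$ for $f=\phi/\|\phi\|_{C^r}$ and final time $n$. Lemma \ref{Lem:Moments} and \eqref{Eq:Norm} give
\begin{equation}\label{Eq:VolterraN}
w_n\le a_n+|\eps|\sum_{t<n}\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_2(n-t)}w_t,
\end{equation}
where
\[
a_n=N^{-1}+\sum_\phi\Lambda_\phi^{-k}\|\phi\|_{C^r}\,\|\langle z_0^{\phi,n}\rangle\|_{L^p}.
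\]
We decrease $\eps_0$ so that Lemma \ref{Lem:Gronwall} applies to \eqref{Eq:VolterraN}. This choice is independent of $p$, $N$ and the initial data.

In the setting of (i), $z_0^{\phi,n}$ is the mean of $N$ independent centred variables bounded by $2$. Hoeffding's inequality gives $a_n\le K\sqrt{p/N}$, and so
\[
\sup_n\big\|\,\|\eta_n\|\,\big\|_{L^p}\le\tilde K\sqrt{p/N}.
\]
For $p>N$ this is also true, because $\|\eta_n\|\le K$. Taking $p=2j$, we get $\E(N\|\eta_n\|^2)^j\le(2e\tilde K^2)^jj!$. Summing the exponential series proves (i), with constant $4e\tilde K^2$.

For (iii), take $\mu_0=\mu_*$, and suppose first that the initial density $\rho$ is positive and smooth. By (M), the law of $(T_*^nx_j(0))_{j\le N}$ converges weakly to $\mu_*^{\otimes N}$. Indeed, products of smooth functions of one variable span dense subspaces of $L^1(M^N)$ and of $C^0(M^N)$. Hoeffding's inequality for $\mu_*^{\otimes N}$, and dominated convergence in the sum over $\phi$, give $\limsup_na_n\le K\sqrt{p/N}$. Hence Lemma \ref{Lem:Gronwall} yields
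\[
\limsup_{n\to\infty}\E\|\mu^N_n-\mu_*\|^p\le\big(K\sqrt{p/N}\big)^p,\qquad p\ge2,
\]
with $K$ independent of $\rho$. The integrand is bounded, so this extends to every density by approximation in $L^1(M^N)$. We sum the exponential series as before, using dominated convergence at fixed $N$.

Finally, given a physical measure, take as initial law the normalised volume on its basin. The time averages of the laws of $x(t)$ converge weakly to that measure. Since $x\mapsto\|\mu^N(x)-\mu_*\|$ is continuous, the last assertion of (iii) follows.
\end{proof}

\begin{remark}\label{Rem:Sharp}
Take $p=2$, $N\ge2$ and $\|f\|_{C^r}\le1$ in the setting of (i). Then $N\|\langle z_0\rangle\|_{L^2}^2=\operatorname{Var}_{\mu_n}(f)+2$, and $\limsup_nw_n\le KN^{-1/2}$ by Lemma \ref{Lem:Gronwall}. Lemma \ref{Lem:Moments} now gives
\[
\limsup_{n\to\infty}\left|N\,\E\,\eta_n(f)^2-\operatorname{Var}_{\mu_*}(f)\right|\le K|\eps| .
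\]
So fluctuations of order $N^{-1/2}$ persist at large times.
\end{remark}

For the marginals we separate the part of the error that is linear in $\eta_t$, and interpolate the rest with many derivatives.

\begin{proof}[Proof of Theorem \ref{Thm:Main} Point (ii)]
\textbf{Step 1: The bias of the empirical measure.}
Let $b_t=\|\E\eta_t\|_{-k-q}$. We show that $b_t\le\tilde K_\alpha N^{-1+\alpha}$. Take $f=\phi\in\mc E$, fix $t<n$ and $u$, and write $s=n-t$, $\psi=\psi_{t+1,n}$ and $\Lambda=\Lambda_\phi$. Let $V_u=\partial_uT_{\mu_t+u\eta_t}$, a random map from $M$ to $\R^d$, and define
\begin{align*}
I_a(\theta)&=\E\int V_u^a\;\phi\circ\psi\circ\Theta_\theta\circ T_{\mu_t+u\eta_t}\,d\mu^N_t,\\
\bar I_a(\theta)&=\E\int V_0^a\;\phi\circ\psi\circ\Theta_\theta\circ T_{\mu_t}\,d\mu_t .
\end{align*}
Then $\frac d{du}\E z(u)=\sum_a\partial_aI_a(0)$.

In the notation of Lemma \ref{Lem:Reg}, $\E V_0=\eps DS(\eps\mu_t)[\E\eta_t]$. That lemma, with $j=k+q$, gives $\|\E V_0\|_{C^2}\le K|\eps|b_t$. By Proposition \ref{Prop:Decay} for one unit with initial density $\rho_0$,
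\begin{equation}\label{Eq:Linear}
\Big|\sum_a\partial_a\bar I_a(0)\Big|\le|\eps|\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_2s}\Lambda^{r+d}\,b_t .
\end{equation}

Next consider $I_a-\bar I_a$. The function $I_a$ is the mean over $i$ of the averages in Proposition \ref{Prop:Curves} with $G=Y_i^a(x(t))\phi(x_i(n))$. The function $\bar I_a$ is such an average for a single unit. Hence, by \eqref{Eq:Eigen},
\[
|D^m(I_a-\bar I_a)|\le\tilde K_m\Lambda^{m+d}e^{m\kappa s}.
\]
Given a test function $\chi$, let $v$ be as in Lemma \ref{Lem:Smoothing} with $f=\phi$, and put $g_u=V_u^a\cdot v\circ T_{\mu_t+u\eta_t}$. Then
\[
\int(I_a-\bar I_a)\chi\,d\theta=\E\left[\eta_t(g_u)+\mu_t(g_u-g_0)\right].
\]
By Lemma \ref{Lem:Reg},
\[
\|g_u\|_{C^k}\le K\|\eta_t\|\|v\|_{C^k},\qquad\|g_u-g_0\|_{C^0}\le K\|\eta_t\|^2\|v\|_{C^1}.
\]
Point (i) gives $\E\|\eta_t\|^2\le\tilde K/N$. With Lemmas \ref{Lem:Smoothing} and \ref{Lem:Memory} we obtain
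\[
\left|\int(I_a-\bar I_a)\chi\,d\theta\right|\le\tilde KN^{-1}\Lambda^{r+d}e^{-\gamma s}\|\chi\|_{C^{r+k}} .
\]
Apply Lemma \ref{Lem:Interp} with $m\ge1+q/\alpha$ and $\vartheta=\Lambda^{-1}N^{-\alpha/q}$. The result is
\begin{equation}\label{Eq:Quadratic}
|D(I_a-\bar I_a)(0)|\le\tilde K_\alpha\Lambda^{q+r+d}N^{-1+\alpha}e^{-c_2s}.
\end{equation}

Since $\E z_0=0$, integrating \eqref{Eq:Linear} and \eqref{Eq:Quadratic} over $u$ and summing over $t$ bounds $|\E\eta_n(\phi)|$. Multiply by $\Lambda_\phi^{-k-q}$ and sum over $\phi$. The series converges by \eqref{Eq:Eigen}, because $k=r+2d+1$. Thus
\[
b_n\le\tilde K_\alpha N^{-1+\alpha}+|\eps|\sum_{t<n}\left(K+\tilde Ke^{-\kappa t}\right)e^{-c_2(n-t)}b_t .
\]
Here $K$ does not depend on $\alpha$. After a last decrease of $\eps_0$, Lemma \ref{Lem:Gronwall} gives the claim at integer times. In continuous time it extends to all $t\geq0$ by \eqref{Eq:LipMean}.

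\medskip\noindent\textbf{Step 2: Marginals.}
The units are exchangeable, so $\E g(x_1(t),\dots,x_j(t))$ differs from $\E(\mu^N_t)^{\otimes j}(g)$ by at most $j^2\|g\|_{C^0}/N$. Expand $(\mu_t+\eta_t)^{\otimes j}(g)$. The terms with one factor $\eta_t$ have expectation at most $K_gb_t$ in absolute value. Those with at least two such factors contribute at most $K_g\E\|\eta_t\|^2\le\tilde K_g/N$.
\end{proof}

\section{The Mixing Assumption for Anosov Systems}\label{Sec:Anosov}

We call the uncoupled system \emph{stably mixing} if it has a $C^\infty$ neighbourhood in which every system mixes exponentially to some measure, with common constants $C,c,r$.

\begin{lemma}\label{Lem:Stable}
A stably mixing system satisfies (M) for every $h$.
\end{lemma}
\begin{proof}
As $\eps\to0$, the dynamics $U_\nu$ frozen at $\nu$ converges to the uncoupled one in $C^\infty$, uniformly in $\nu\in\mc P$. So for small $|\eps|$ each $U_\nu$ mixes exponentially to a measure $\mu(\nu)$, with common constants. For smooth $f$, the function $\nu\mapsto\mu(\nu)(f)$ is the uniform limit of the weakly continuous functions $\nu\mapsto\int f\circ U_\nu^t\,d\lambda$. Hence $\nu\mapsto\mu(\nu)$ is a continuous self-map of $\mc P$. It has a fixed point $\mu_*$ by the Schauder--Tychonoff theorem.
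\end{proof}

Mixing theorems for flows are usually stated for the SRB measure. The standard argument below converts them to the form \eqref{Eq:Mix}. It uses two classical facts about a smooth transitive Anosov flow \cite{Ano,BR}. First, strong stable holonomies between nearby smooth transversals of bounded geometry are uniformly bi-H\"older and absolutely continuous, with positive, uniformly H\"older Jacobians. Second, the SRB measure has full support, and its conditional densities on weak unstable plaques are positive and uniformly H\"older.

\begin{lemma}\label{Lem:Convert}
Let $U^t$ be a smooth transitive Anosov flow with SRB measure $\mu$. Suppose that for every $\beta\in(0,1)$ there are $C',c'>0$ with
\[
|\mu((f\circ U^t)g)-\mu(f)\mu(g)|\le C'e^{-c't}\|f\|_{C^\beta}\|g\|_{C^\beta}.
\]
Then $U^t$ mixes exponentially to $\mu$, with $r=2$.
\end{lemma}
\begin{proof}
By a partition of unity we may assume that the function $g$ in \eqref{Eq:Mix} is supported in a fixed small closed ball $B$. Let $\pi$ project a neighbourhood of $B$ onto a weak unstable disc along local strong stable leaves. Let $\chi\ge0$ be smooth, supported in that neighbourhood, and equal to $1$ near $B$.

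Disintegrate $\lambda$ on a smooth foliation by transversals, and $\mu$ on weak unstable plaques. The facts above show that $\pi_*(g\lambda)$ and $\pi_*(\chi\mu)$ have H\"older densities $p_g$ and $p$. Moreover $\|p_g\|_{C^\beta}=O(\|g\|_{C^1})$ for some $\beta>0$, the density $p_g$ is supported in $\pi(B)$, and $p>0$ on $\pi(B)$. So $\tilde g=\chi\cdot(p_g/p)\circ\pi$ is H\"older, with a fixed exponent and norm $O(\|g\|_{C^1})$, and $\pi_*(\tilde g\mu)=\pi_*(g\lambda)$.

Replacing $f\circ U^t$ by $f\circ U^t\circ\pi$ costs an exponentially small multiple of $\|f\|_{C^1}$. Hence $\int(f\circ U^t)g\,d\lambda$ is exponentially close to $\mu((f\circ U^t)\tilde g)$. By hypothesis the latter is exponentially close to $\mu(f)\mu(\tilde g)=\mu(f)\int g\,d\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Anosov}]
For Anosov systems (H) is immediate. For a toral automorphism, let $E^u$ and $E^{cs}$ be the sums of the generalised eigenspaces with eigenvalues of modulus greater than one and at most one. It remains to check (M).

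(a) A transitive Anosov diffeomorphism of a connected manifold is topologically mixing. Gou\"ezel and Liverani \cite[Section 2]{GL} construct a Banach space of distributions that contains $C^r$ densities, and on which $C^r$ functions act continuously, for some $r$. The transfer operator of $T$ has a spectral gap on this space. By their stability theorem, the powers of the transfer operators of all nearby maps converge to rank-one projections, with a common exponential bound. Thus $T$ is stably mixing, and Lemma \ref{Lem:Stable} applies.

(b) Field, Melbourne and T\"or\"ok \cite{FMT} proved that nontrivial attracting basic sets are mixing for a $C^1$-open and $C^\infty$-dense set of Axiom A flows. So the smooth transitive Anosov fields contain an open and dense set $\mc O$ of topologically mixing ones. Tsujii and Zhang \cite{TZ} proved that a smooth topologically mixing Anosov flow in dimension three has exponential decay of correlations for H\"older observables, with respect to every equilibrium state of a H\"older potential. This includes the SRB measure. By Lemma \ref{Lem:Convert}, every field in $\mc O$ satisfies \eqref{Eq:Mix} with $r=2$.

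Uniform constants come from Baire's theorem. Let $\mc O_j$ be the set of fields in $\mc O$ that satisfy \eqref{Eq:Mix}, for some $\mu\in\mc P$, with $C=j$, $c=1/j$ and $r=2$. This set is closed in $\mc O$: along a convergent sequence of fields, pass to a subsequence on which the measures converge, and take the limit in \eqref{Eq:Mix} for fixed $t,f,g$. The sets $\mc O_j$ cover $\mc O$, which is open in a Fr\'echet space. Hence the union of their interiors is open and dense in $\mc O$. Its elements are stably mixing, and Lemma \ref{Lem:Stable} applies.

(c) Since $h_\mu=0$, the dynamics frozen at $\mu$ is the uncoupled one for every $\eps$. So (M) holds with $\mu_*=\mu$ as soon as the uncoupled system satisfies \eqref{Eq:Mix}. For mixing Anosov flows in dimension three this was shown in (b). In the other two cases $\mu$ is a smooth volume. Then \eqref{Eq:Mix} is the exponential decay of correlations proved by Liverani \cite{Liv} for contact Anosov flows and by Lind \cite{Lin} for ergodic toral automorphisms.
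\end{proof}

\appendix
\section{Appendix}\label{App}

We record the regularity of $\nu\mapsto T_\nu$, its consequences for admissible maps, and a Gronwall inequality. Let $\mc K=\{\eps\nu:|\eps|\le1,\ \nu\in\mc P\}$. This set is compact in $H^{-j}$ for $j>d$.

\begin{lemma}\label{Lem:Reg}
For each integer $j>d$ there is a smooth map $S$ from a neighbourhood of $\mc K$ in $H^{-j}$ to $C^j(M,\R^d)$ such that $T_\nu=S(\eps\nu)$ and $S(0)=T$. Each derivative of $S$ is bounded on $\mc K$. In continuous time, any two solutions of \eqref{Eq:SC} satisfy, for $0\le\tau\le1$,
\begin{equation}\label{Eq:Lip}
\|\nu'_\tau-\nu_\tau\|\le K\|\nu'_0-\nu_0\|.
\end{equation}
If $\nu'_0$ is random and $\nu_0$ is not, then also
\begin{equation}\label{Eq:LipMean}
\|\E\nu'_\tau-\nu_\tau\|_{-k-q}\le K\|\E\nu'_0-\nu_0\|_{-k-q}+K\,\E\|\nu'_0-\nu_0\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
In discrete time put $S(\sigma)(x)=T(\exp_xh_\sigma(x))$. The map $\sigma\mapsto h_\sigma$ is bounded and linear from $H^{-j}$ to $C^j$ vector fields, and composition on the left with a smooth map is smooth on $C^j$.

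In continuous time extend $X$ and $h$ to smooth compactly supported maps on $\R^d$ and $\R^{2d}$. Consider the ordinary differential equation in $C^j(M,\R^d)$
\[
\dot Z_\tau(x)=X(Z_\tau(x))+\sigma\big(h(Z_\tau(x),Z_\tau(\cdot))\big),\qquad Z_0(x)=x .
\]
The map sending $Z$ to $h(Z(x),Z(y))$ is smooth into the space of functions with $j$ continuous derivatives in each variable. So the right-hand side is smooth in $(Z,\sigma)$. For $\sigma=\eps\nu\in\mc K$, the flow of $X+\eps h_{\nu_\tau}$ is a solution on $[0,1]$. Hence $Z_\tau(\sigma)$ exists on $[0,1]$ and is smooth in $(\tau,\sigma)$ for $\sigma$ near $\mc K$. Put $S=Z_1$. In both cases the derivatives are bounded on $\mc K$ by compactness.

Now write $\eta=\nu'_0-\nu_0$, $Z=Z_\tau(\eps\nu_0)$ and $Z'=Z_\tau(\eps\nu'_0)$. Then
\[
(\nu'_\tau-\nu_\tau)(f)=\eta(f\circ Z)+\nu'_0(f\circ Z'-f\circ Z).
\]
The maps $Z^{\pm1}$ are diffeomorphisms of $M$ with uniformly bounded derivatives of each order, so composition with $Z$ is bounded on every $H^j$. Also $\|Z'-Z\|_{C^k}\le K\|\eta\|$ and $H^k\subset C^1$. This proves \eqref{Eq:Lip}. By Taylor's formula, the last term equals
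\[
\nu_0\big(\nabla f(Z)\cdot\eps DZ_\tau(\eps\nu_0)[\eta]\big)+O\big(\|f\|_{C^{k+1}}\|\eta\|^2\big).
\]
Since $H^{k+q}\subset C^{k+1}$, taking expectations proves \eqref{Eq:LipMean}.
\end{proof}

Below, $\partial_i$ denotes a partial derivative in the coordinates of the $i$-th unit, and differences are taken in $\R^d$.

\begin{lemma}
The admissible map \eqref{Eq:Adm} is smooth and satisfies
\begin{gather}
|\partial_{i_1}\cdots\partial_{i_m}F_j|\le K_mN^{1-\#\{j,i_1,\dots,i_m\}},\label{Eq:Tensor}\\
|F_j(x)-T(x_j)|\le K|\eps|,\qquad\sum_j|(DF\,\xi)_j-DT\,\xi_j|\le K|\eps|\sum_j|\xi_j|,\label{Eq:Close}\\
|\partial_uF_j|_m(x)\le K_m|\eps|\left(\|\mu^N(x)-\nu\|+N^{-1}\right).\label{Eq:Y}
\end{gather}
\end{lemma}
\begin{proof}
Use Lemma \ref{Lem:Reg} with a Sobolev index at least $k$, and so large that $y\mapsto\delta_y$ is $C^{m+1}$. We have $F_j(x)=S(\sigma(x))(x_j)$ with $\sigma(x)=\eps(1-u)\nu+\eps u\mu^N(x)$. The derivatives of $\sigma$ in one unit are $O(|\eps|/N)$, and its mixed derivatives in two different units vanish. In the chain rule, each distinct index other than $j$ thus contributes at least one factor $1/N$. This is \eqref{Eq:Tensor}. The same observation and $\|S(\sigma)-S(0)\|_{C^1}\le K|\eps|$ give \eqref{Eq:Close}. Finally,
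\[
\partial_uF_j=\eps DS(\sigma(x))[\mu^N(x)-\nu](x_j).
\]
In each term of a derivative of this expression, the vector $\mu^N(x)-\nu$ is either left unchanged or replaced by one of norm $O(1/N)$. This gives \eqref{Eq:Y}.
\end{proof}

\begin{lemma}\label{Lem:Gronwall}
Let $A\ge1$, $A'\ge0$, $b>0$ and $|\eps|\le1$ satisfy $|\eps|A\sum_{s\ge1}e^{-bs}\le1/4$. Let $w_n,a_n\ge0$, with $a_n$ bounded, and suppose that
\[
w_n\le a_n+|\eps|\sum_{t<n}\left(A+A'e^{-\kappa t}\right)e^{-b(n-t)}w_t .
\]
Then $\sup w_n\le A''\sup a_n$, where $A''$ depends only on $A,A',\kappa$. Moreover $\limsup w_n\le2\limsup a_n$.
\end{lemma}
\begin{proof}
Choose $t_0$ with $A'e^{-\kappa t_0}\le A$. By induction, $w_t\le(1+A+A')^t\sup a_n$. So the terms with $t<t_0$ contribute at most a constant times $\sup a_n$. The other terms contribute at most $\frac12\max_{t<n}w_t$. This proves the first claim. Since $w_n$ is bounded, taking upper limits gives $\limsup w_n\le\limsup a_n+\frac14\limsup w_n$.
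\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ano} D.~V. Anosov, Geodesic flows on closed Riemannian manifolds of negative curvature, \emph{Proc. Steklov Inst. Math.} 90 (1967).
\bibitem{BL} W.~Bahsoun and C.~Liverani, Mean field coupled dynamical systems: bifurcations and phase transitions, \emph{Adv. Math.} 463 (2025).
\bibitem{BLS} W.~Bahsoun, C.~Liverani and F.~M. S\'elley, Globally coupled Anosov diffeomorphisms: statistical properties, \emph{Comm. Math. Phys.} 400 (2023).
\bibitem{BKZ} J.-B. Bardet, G.~Keller and R.~Zweim\"uller, Stochastically stable globally coupled maps with bistable thermodynamic limit, \emph{Comm. Math. Phys.} 292 (2009).
\bibitem{BR} R.~Bowen and D.~Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975).
\bibitem{BH} W.~Braun and K.~Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, \emph{Comm. Math. Phys.} 56 (1977).
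\bibitem{Cas} R.~Castorrini, Mean-field limit and Vlasov equation for a Gaussian-thermostatted Lorentz gas, arXiv:2610.27992.
\bibitem{Che} R.~Cheng, Propagation of chaos and Gaussian fluctuations for mean-field coupled maps, arXiv:2608.25772.
\bibitem{DT} F.~Delarue and A.~Tse, Uniform in time weak propagation of chaos on the torus, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 61 (2025).
\bibitem{Dob} R.~L. Dobrushin, Vlasov equations, \emph{Funct. Anal. Appl.} 13 (1979).
\bibitem{Dol} D.~Dolgopyat, On differentiability of SRB states for partially hyperbolic systems, \emph{Invent. Math.} 155 (2004).
\bibitem{ETT} S.~Ekstroem, M.~Tanzi and G.~Tenaglia, Uniformly expanding coupled maps: self-consistent transfer operators and propagation of chaos, arXiv:2209.13571, 2026 version.
\bibitem{FMT} M.~Field, I.~Melbourne and A.~T\"or\"ok, Stability of mixing and rapid mixing for hyperbolic flows, \emph{Ann. of Math.} 166 (2007).
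\bibitem{Gal} S.~Galatolo, Self-consistent transfer operators: invariant measures, convergence to equilibrium, linear response and control of the statistical properties, \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{GL} S.~Gou\"ezel and C.~Liverani, Banach spaces adapted to Anosov systems, \emph{Ergodic Theory Dynam. Systems} 26 (2006).
\bibitem{HR} D.~Han-Kwan and G.~Rivi\`ere, Nonlinear chaotic Vlasov equations, preprint (2024).
\bibitem{Jar} E.~J\"arvenp\"a\"a, An SRB-measure for globally coupled circle maps, \emph{Nonlinearity} 10 (1997).
\bibitem{Kan} K.~Kaneko, Globally coupled chaos violates the law of large numbers but not the central-limit theorem, \emph{Phys. Rev. Lett.} 65 (1990).
\bibitem{Kel} G.~Keller, An ergodic theoretic approach to mean field coupled maps, in \emph{Fractal Geometry and Stochastics II}, Birkh\"auser (2000).
\bibitem{LL} D.~Lacker and L.~Le Flem, Sharp uniform-in-time propagation of chaos, \emph{Probab. Theory Related Fields} 187 (2023).
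\bibitem{Lin} D.~A. Lind, Dynamical properties of quasihyperbolic toral automorphisms, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
\bibitem{Liv} C.~Liverani, On contact Anosov flows, \emph{Ann. of Math.} 159 (2004).
\bibitem{MM} S.~Mischler and C.~Mouhot, Kac's program in kinetic theory, \emph{Invent. Math.} 193 (2013).
\bibitem{NT} A.~Ni and Y.~Tong, Recursive divergence formulas for perturbing unstable transfer operators and physical measures, \emph{J. Stat. Phys.} 190 (2023).
\bibitem{OSBA} E.~Ott, P.~So, E.~Barreto and T.~Antonsen, The onset of synchronization in systems of globally coupled chaotic and periodic oscillators, \emph{Physica D} 173 (2002).
\bibitem{PRK} A.~S. Pikovsky, M.~G. Rosenblum and J.~Kurths, Synchronization in a population of globally coupled chaotic oscillators, \emph{Europhys. Lett.} 34 (1996).
\bibitem{Rue} D.~Ruelle, Differentiation of SRB states, \emph{Comm. Math. Phys.} 187 (1997).
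\bibitem{ST} F.~M. S\'elley and M.~Tanzi, Linear response for a family of self-consistent transfer operators, \emph{Comm. Math. Phys.} 382 (2021), arXiv:2001.01317.
\bibitem{Tan} M.~Tanzi, Mean-field coupled systems and self-consistent transfer operators: a review, \emph{Boll. Unione Mat. Ital.} 16 (2023).
\bibitem{TT} G.~Tenaglia and M.~Tanzi, Uniform in time propagation of chaos for noisy mean-field coupled maps, arXiv:2609.05769.
\bibitem{TZ} M.~Tsujii and Z.~Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023).
\bibitem{WS} S.~Watanabe and S.~H. Strogatz, Constants of motion for superconducting Josephson arrays, \emph{Physica D} 74 (1994).
\end{thebibliography}

\end{document}
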